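\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\mathcal O}
\newcommand{\LO}{\mathcal{LO}}
\newcommand{\OG}{\mathcal{OG}}
\newcommand{\HG}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\bH}{\overline H}
\newcommand{\sy}{\mathfrak{sp}}
\newcommand{\ham}{\mathfrak{ham}}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
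\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Kontsevich's theorem before stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich's theorem, in the form proved by Conant and Vogtmann, identifies
the graph homology of a cyclic operad with the homology of the limit of a
sequence of Lie algebras $\LO_n$. We remove the limit: for every cyclic operad
and every $n$, the homology of $\LO_n$ is computed by a double complex of hairy
graphs. For the Lie, associative and commutative operads we find exactly the
weights in which graph homology alone gives the answer, and we determine the
growth of the Euler characteristic beyond them. In all three cases the homology
is infinite-dimensional for every $n$. In the commutative case we also prove
that it is finite-dimensional in each degree. The same arguments show that, for
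every $n\geq1$, the Gelfand--Fuchs cohomology of formal Hamiltonian vector
fields on $\R^{2n}$ is finite-dimensional in each degree and non-zero in
infinitely many degrees.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{K1} and \cite{K2} Kontsevich attached a sequence of Lie algebras to
each of the commutative, associative and Lie operads, and described the homology
of its limit by means of graphs. Conant and Vogtmann \cite{CV} gave a complete
proof, valid for any cyclic operad $\Op$ with finite-dimensional components.
They map the Chevalley--Eilenberg complex of the $n$th Lie algebra $\LO_n$ to the
graph complex by a chain map $\psi_n\colon\wedge\LO_n\to\OG$, and their main
theorem says that $\psi_\infty$ is an isomorphism on homology. For a fixed $n$
their argument reaches only graphs with a bounded number of edges. The subject
of this paper is the whole homology of $\LO_n$ for fixed $n$.

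Our general result (Theorem~\ref{main}) extends $\psi_n$ to an exact sequence of
chain complexes
\[
0\to(\wedge\LO_n)^{\sy(2n)}\xrightarrow{\ \psi_n\ }\OG\to\HG^1\to\HG^2\to\cdots ,
\]
in which each $\HG^p$ is an explicit sum of hairy graph complexes. There is a
similar sequence for every irreducible representation of $\sy(2n)$. The theorem
of Conant and Vogtmann is the limiting case. Hairy graphs were introduced, and
related to the stable homology, by Conant, Kassabov and Vogtmann
\cite{CKV1,CKV2}. The closest earlier work for finite $n$ is that of Powell
\cite{Po}. He has a spectral sequence converging to $H_*(\LO_n)$ whose input is
built from Ext groups over a Brauer category; these groups are themselves
unstable data, and hairy graph homology describes the stabilization. Our
sequence gives a spectral sequence whose input is hairy graph homology itself.
It is obtained by applying Powell's formalism to a free resolution due to Sam,
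Snowden and Weyman \cite{SSW}.

Most of the work goes into Kontsevich's three operads. After a factor
$H_*(\sy(2n))$ is split off, $\psi_n$ is an isomorphism in a given even weight
$w$ exactly when $3w\le 2n$ in the Lie and associative cases, and exactly when
$w\le 2n$ in the commutative case. We show that infinitely much homology lies
beyond this range, for every $n$. If $\chi_w$ is the Euler characteristic in
weight $w$, then $\limsup|\chi_w|^{1/w}=2n$ in the Lie and associative cases,
while in the commutative case
\begin{equation}\label{eq:growth}
\log\sum_{w\le W}|\chi_w|\ \sim\
(2n+1)\cos\Big(\frac{\pi}{2n+1}\Big)\,\zeta(2n+1)^{\frac1{2n+1}}
\Big(\frac W{2n}\Big)^{\frac{2n}{2n+1}}\qquad(W\to\infty).
\end{equation}
For the much faster growth at $n=\infty$ see \cite{HZ,BV,Bo}.

The commutative case predates graph homology, since it concerns the Lie algebra
$\ham_{2n}$ of Hamiltonian vector fields. Gelfand, Kalinin and Fuchs \cite{GKF}
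found an unexpected class in the cohomology of $\ham_2$ in 1972. Perchik
\cite{Pe} gave a generating function for the Euler characteristic, and detected
many more classes by expanding it; see Kotschick and Morita \cite{KM} for later
computations and the connection with graphs. To our knowledge it was not known,
for any $n$, whether the total cohomology is infinite-dimensional. Finiteness in
each degree was established by Fuchs \cite{F} for the plane, and we know of no
proof for general $n$. (Feigin, Kanel-Belov and Khoroshkin \cite{FKK} prove it
for graded subalgebras of finite codimension in the Lie algebra of \emph{all}
formal vector fields, as Gelfand had conjectured, but $\ham_{2n}$ has infinite
codimension there.) We settle both questions for all $n$: the cohomology of
$\ham_{2n}$ is finite-dimensional in each degree and non-zero in infinitely many
degrees (Corollary~\ref{GF}). We also show that commutative graph homology
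detects only a finite-dimensional part of the homology at any fixed $n$
(Corollary~\ref{rank}).

Section 2 treats arbitrary cyclic operads. In Section 3 we turn to the Lie
operad, where the growth comes from a branch point of the generating function,
and Section 4 gives the changes needed for the associative operad. Section 5 is
devoted to the commutative operad. There \eqref{eq:growth} is proved by a saddle
point estimate on the compact symplectic group, and finiteness in each degree by
an induction which alternates between holonomic $D$-modules and the Weil
complex.

\section{The general case}

In this section the ground field $\Bbbk$ is any field of characteristic zero.
From Section~\ref{sec:euler} on we take $\Bbbk=\C$. The three classical operads
are defined over $\mathbb Q$, so nothing is lost by this.

\subsection{Review of spiders, graphs and Lie algebras}

We follow the terminology of \cite{CV}. A \emph{spider} with $m\geq2$ legs is an
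element of $\Op[m-1]$, with inputs and output treated alike; such spiders form a
$\Sigma_m$-module $\mathcal{OS}[m]$. Composing along a leg $a$ of $S$ and a leg
$b$ of $S'$ gives the \emph{mating} $(S,a)\circ(b,S')$. We do not require
$\Op[m]$ to be finite-dimensional, nor $\Op$ to have a unit. In particular the
spiders with at least three legs form a cyclic operad $\Op^+$.

Let $(V,\omega)$ be a symplectic vector space of dimension $2n$, and write
$\sy=\sy(2n)$. Then
\[
\LO_n=\bigoplus_{m\ge2}(\mathcal{OS}[m]\otimes V^{\otimes m})_{\Sigma_m}
\]
is a Lie algebra. The bracket is the sum of all matings, each multiplied by the
value of $\omega$ on the labels of the two legs used.

An \emph{$\Op$-graph with $s$ hairs} is an ordered list of spiders in which $s$
legs are numbered $1,\dots,s$ and the others are joined in pairs to form
directed edges. It need not be connected, and may be empty. It is linear in each
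spider, and changes sign when two spiders are interchanged or an edge is
reversed. These graphs span a chain complex $\HG[s]$, graded by the number of
vertices (spiders). The boundary $\partial_E$ is a sum over the edges which are
not loops: one arranges that the edge runs from the first vertex to the second,
and mates these two spiders along it. For a partition $\lambda$ of $s$, with
irreducible $\Sigma_s$-module $[\lambda]$, put
\[
\HG_\lambda=(\HG[s]\otimes[\lambda])_{\Sigma_s}.
\]
Thus $\HG_\emptyset$ is the graph complex $\OG$. The map $\psi_n$ joins the legs
of a wedge of spiders in pairs in all possible ways, with a factor
$\omega(v_a,v_b)$ for an edge from a leg labeled $v_a$ to a leg labeled $v_b$.

A wedge or graph made of $k$ spiders with $m$ legs in all has \emph{degree} $k$
and \emph{weight} $w=m-2k$. All of our maps preserve weight, and we indicate
weight by a subscript.

The module $\wedge\LO_n$ is a direct sum of finite-dimensional $\sy$-modules, so
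passing to an isotypic component commutes with homology. If $\Op$ has a unit
then $\sy$ is a subalgebra of $\LO_n$, so it acts trivially on homology, and
$(\wedge\LO_n)^{\sy}$ computes $H_*(\LO_n)$. Write $\LO_n^+$ and $\OG^+$ for the
Lie algebra and graph complex of $\Op^+$, and let
\[
\psi_n^+\colon\bH_*:=H_*(\LO_n^+)^{\sy}\longrightarrow H_*(\OG^+)
\]
be the map induced by $\psi_n$. Both sides vanish in odd weights. If $\Op[1]$ is
spanned by the unit, as in the three classical cases, then
\begin{equation}\label{eq:split}
H_*(\LO_n)\cong H_*(\sy)\otimes\bH_*
\end{equation}
by Hochschild--Serre \cite{HS}; see \cite[\S2]{MSS}.

\subsection{Contraction modules}

Chevalley--Eilenberg complexes and hairy graph complexes are values of a single
exact functor. This observation is due to Powell \cite{Po}; we give the
elementary version that we need.

\begin{definition}
A \emph{contraction module} $N$ assigns a vector space $N[I]$ to each finite set
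$I$, and a map $c_{ab}\colon N[I]\to N[I\setminus\{a,b\}]$ to each pair of
distinct elements of $I$. These data are natural for bijections,
$c_{ba}=-c_{ab}$, and the maps for disjoint pairs commute.
\end{definition}

Let $T_k[I]$ be spanned by the wedges $S_1\wedge\dots\wedge S_k$ of spiders whose
sets of legs partition $I$. Define
$\gamma_{ab}\colon T_k[I]\to T_{k-1}[I\setminus\{a,b\}]$ to be zero when $a$ and
$b$ lie on the same spider. Otherwise reorder the wedge so that $a$ is on $S_1$
and $b$ is on $S_2$, and replace $S_1\wedge S_2$ by $(S_1,a)\circ(b,S_2)$. Then
$\gamma_{ba}=-\gamma_{ab}$, and we may set
\[
\cC_k(N)=\bigoplus_{m\geq0}(T_k[m]\otimes N[m])_{\Sigma_m},\qquad
\partial=\sum_{a<b}\gamma_{ab}\otimes c_{ab},
\]
where $[m]$ stands for $[\{1,\dots,m\}]$. The functor $\cC$ is exact, since the
characteristic is zero, and it takes morphisms to maps which commute with
$\partial$.

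We need two examples. For $N[I]=V^{\otimes I}$, with $c_{ab}$ the contraction by
$\omega$, the complex $\cC(N)$ is the Chevalley--Eilenberg complex $\wedge\LO_n$.
Next let $\Ch_s[I]$ be spanned by the diagrams in which $s$ points of $I$ are
numbered $1,\dots,s$ and the rest are paired by directed chords, with a change of
sign when a chord is reversed. Let $c_{ab}$ erase the chord $a\to b$, and kill
the diagrams in which $a$ and $b$ are not paired. A diagram prescribes how to
join the legs, and comparing definitions gives $\cC(\Ch_s)=\HG[s]$.

\subsection{Resolving the symplectic covariants}

Write $\ell(\lambda)$ for the number of rows of a partition $\lambda$. The
irreducible finite-dimensional $\sy$-modules $V_{[\mu]}$ are indexed by the
partitions with $\ell(\mu)\le n$.

\begin{definition}
Given a partition $\lambda$ with $\ell(\lambda)>n$, remove the border strip of
$2(\ell(\lambda)-n-1)$ boxes which starts at the first box of the last row. This
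step fails if the strip is empty, does not exist, or does not leave a partition.
Repeat until at most $n$ rows remain. Let $\Pi^p(\mu)$ be the set of partitions
for which the process ends at $\mu$, and for which the numbers of columns
occupied by the removed strips add up to $p$.
\end{definition}

For example $\Pi^0(\mu)=\{\mu\}$ and $\Pi^1(\emptyset)=\{(1^{2n+2})\}$.

Let $E$ be a vector space with basis $e_1,e_2,\dots$, and let $\mathbb S_\lambda$
denote the Schur functor. The form $\omega$ makes $B=\Sym(E\otimes V^*)$ an
algebra over $A=\Sym(\wedge^2E)$. Put $B_\mu=(B\otimes V_{[\mu]})^{\sy}$. The
theorem of Sam, Snowden and Weyman \cite[Theorem 3.6 and (3.2)]{SSW} states that
\begin{equation}\label{eq:SSW}
\Tor_p^A(B_\mu,\Bbbk)\cong\bigoplus_{\lambda\in\Pi^p(\mu)}\mathbb S_\lambda E .
\end{equation}

\subsection{Relation between hairy graphs and Lie algebra homology}

\begin{theorem}\label{main}
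Let $\Op$ be a cyclic operad, let $n\geq1$ and let $\ell(\mu)\le n$. Put
$\HG^p=\bigoplus_{\lambda\in\Pi^p(\mu)}\HG_\lambda$.
\begin{itemize}
\item[i)] There is an exact sequence of chain complexes, natural in $\Op$,
\[
0\to\Hom_{\sy}(V_{[\mu]},\wedge\LO_n)\to\HG^0\to\HG^1\to\HG^2\to\cdots .
\]
For $\mu=\emptyset$ the first map is $\psi_n$. The second is then a non-zero
multiple of the map which cuts $n+1$ edges in all possible ways, numbering the
tail and head of the $j$th cut edge $2j-1$ and $2j$.
\item[ii)] The space $\Hom_{\sy}(V_{[\mu]},H_j(\LO_n))$ is the $j$th homology of
the total complex, whose $j$-chains are $\bigoplus_p\HG^p_{j+p}$. If $\Op$ has a
unit and $\mu=\emptyset$, this space is all of $H_j(\LO_n)$.
\item[iii)] If $\Op=\Op^+$, there is a convergent spectral sequence
\[
E^1_{-p,k}=\bigoplus_{\lambda\in\Pi^p(\mu)}H_k(\HG_\lambda)
\ \Longrightarrow\ \Hom_{\sy}(V_{[\mu]},H_{k-p}(\LO_n)).
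\]
\end{itemize}
\end{theorem}

\begin{proof}
Let $M$ be an $A$-module with a compatible polynomial action of $GL(E)$. For a
finite set $I$ of indices, let $M\langle I\rangle$ be the weight space of $M$ in
which $e_a$ occurs once for $a\in I$ and not at all for $a\notin I$.
Multiplication by $e_a\wedge e_b\in A$ maps $M\langle I\setminus\{a,b\}\rangle$
to $M\langle I\rangle$. The transposes of these maps make
$M^\vee[I]=M\langle I\rangle^*$ a contraction module, and $M\mapsto M^\vee$ is an
exact contravariant functor.

We have $B^\vee[I]=V^{\otimes I}$, so
$B_\mu^\vee[I]=\Hom_{\sy}(V_{[\mu]},V^{\otimes I})$ and
$\cC(B_\mu^\vee)=\Hom_{\sy}(V_{[\mu]},\wedge\LO_n)$. Up to sign, the monomials in
$(A\otimes E^{\otimes s})\langle I\rangle$ correspond to the diagrams spanning
$\Ch_s[I]$, and multiplication by $e_a\wedge e_b$ adds the chord $a\to b$. The
dual basis therefore identifies $(A\otimes E^{\otimes s})^\vee$ with $\Ch_s$. It
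follows that $\cC((A\otimes\mathbb S_\lambda E)^\vee)=\HG_\lambda$.

Polynomial representations are semisimple, so $B_\mu$ has an equivariant minimal
free resolution, with $p$th term $A\otimes\Tor^A_p(B_\mu,\Bbbk)$. By
\eqref{eq:SSW}, the functor $M\mapsto\cC(M^\vee)$ turns it into the sequence of
i).

For $\mu=\emptyset$ the augmentation $A\to B_\emptyset$ sends a chord diagram to
the corresponding product of copies of $\omega$, so its transpose induces
$\psi_n$. The next map $A\otimes\wedge^{2n+2}E\to A$ is non-zero. There is just
one copy of $\wedge^{2n+2}E$ in $A$, and it is spanned by Pfaffians. So up to a
scalar this map pairs off the $2n+2$ numbered points in all ways, with signs,
and its transpose is the cutting map.

For ii), filter the total complex of the whole exact sequence by the number of
vertices. The filtration is increasing, bounded below and exhaustive, and its
quotients are acyclic by i). So this total complex is acyclic. For iii), filter
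by $p$ instead. A graph of weight $w$ now has at most $w$ vertices and at most
$3w$ hairs, so the double complex is bounded in each weight.
\end{proof}

\begin{corollary}\label{range}
The map $\psi_n\colon(\wedge\LO_n)^{\sy}\to\OG$ is injective, and it is bijective
in degree $k$ and weight $w$ if $\HG_{(1^{2n+2})}$ vanishes in that degree and
weight. This is so whenever $w+2k\le2n$. Hence if $\Op$ has a unit,
$H_k(\LO_n)_w\to H_k(\OG)_w$ is onto for $w+2k\le2n$ and bijective for
$w+2k\le2n-2$.
\end{corollary}

\begin{proof}
The cokernel of $\psi_n$ embeds in $\HG_{(1^{2n+2})}$, and a graph of degree $k$
and weight $w$ has only $w+2k$ legs. Now use the long exact homology sequence.
\end{proof}

Letting $n\to\infty$ gives the isomorphism of \cite[Theorem 1]{CV}, without its
finiteness hypothesis. Corollary~\ref{range} uses only the beginning of the
resolution, which amounts to the two fundamental theorems of invariant theory.

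\begin{remark}
Some hypothesis is needed in iii). If $\Op$ has a unit then $\HG[s]$ is acyclic
for $s>0$ \cite{Po}, although $H_*(\LO_n)$ depends on $n$. For the classical
operads one applies iii) to $\Op^+$ and then uses \eqref{eq:split}.
\end{remark}

\subsection{Euler characteristics}\label{sec:euler}

From now on $\Op$ is one of the three classical operads, $n\geq1$ is fixed, and
$d=2n$. Implied constants may depend on $n$. Let $\g_w$ be the weight $w$ part of
$\LO_n$, and put
\[
\chi_w=\sum_k(-1)^k\dim(\bH_k)_w,\qquad\chi(t)=\sum_w\chi_wt^w .
\]
Let $G$ be the compact form of $Sp(V)$, with Haar measure of total mass $1$. For
$g\in G$ set
\[
L(t,g)=\sum_{w\geq1}\tr(g|\g_w)\,t^w,\qquad
F(t,g)=\prod_{w\ge1}\det(1-t^wg|\g_w)=\exp\Big(-\sum_{m\geq1}\frac{L(t^m,g^m)}m\Big).
\]
Then $F$ is the alternating sum of the characters of the $\wedge^k\LO_n^+$, so
\begin{equation}\label{eq:integral}
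\chi(t)=\int_GF(t,g)\,dg
\end{equation}
in the open disk of convergence of $L(t,1)$. For the commutative operad this is
Perchik's formula \cite{Pe}, as adapted in \cite{KM}. That it applies to the
other two operads is noted in \cite{MSS}.

\section{The Lie case}

\begin{theorem}\label{lie}
Let $\Op$ be the Lie operad and let $n\geq1$.
\begin{itemize}
\item[i)] For even $w>0$, the map $\psi^+_n$ is an isomorphism in weight $w$ if
and only if $3w\le2n$.
\item[ii)] $\limsup_w|\chi_w|^{1/w}=\limsup_w(\dim(\bH_*)_w)^{1/w}=2n$. In
particular $H_*(\LO_n)$ is infinite-dimensional.
\end{itemize}
\end{theorem}

\subsection{The stable range}

The cycle used below is built from the sum over all chord diagrams, which Morita
\cite{Mo} used to produce relations among tautological classes.

\begin{proof}[Proof of Theorem~\ref{lie} i)]
Chains of weight $w$ have degree $k\le w$, so Corollary~\ref{range} gives an
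isomorphism of complexes when $3w\le 2n$.

Suppose $3w>2n$, and let $I=\{1,\dots,3w\}$. Let $\varepsilon_I\in\Ch_0[I]$ be the
sum over all pairings $a_1\to b_1,a_2\to b_2,\dots$, each taken with the sign of
the permutation $(a_1,b_1,a_2,b_2,\dots)$. It spans a copy of the sign
representation of $\Sigma_{3w}$, and
$c_{ab}\varepsilon_I=\pm\varepsilon_{I\setminus\{a,b\}}$. Let $y$ be the
three-legged spider given by the Lie bracket, which is alternating in its legs.
Put
\[
z=(y\wedge\dots\wedge y)\otimes\varepsilon_I\in(T_w[I]\otimes\Ch_0[I])_{\Sigma_{3w}}\subset\OG^+ .
\]
The module $T_w[I]$ is induced from $\Sigma_3\wr\Sigma_w$, and this subgroup acts
on $y\wedge\dots\wedge y$ by the sign character of $\Sigma_{3w}$. Hence $z\ne0$.
Each term of $\partial_Ez$ contains a mating of two copies of $y$,
antisymmetrized in its four legs, and this vanishes by the Jacobi identity. So
$z$ is a cycle.

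Since $\wedge^{3w}V=0$, the image of $V^{\otimes I}$ in $\Ch_0[I]$ does not
contain the sign representation. Therefore $z$ is not in the image of $\psi_n$.
There are no boundaries of degree $w$ and weight $w$, so the class of $z$ is not
in the image of $\psi_n^+$.
\end{proof}

\subsection{Growth of the homology}

\begin{proof}[Proof of Theorem~\ref{lie} ii)]
We have $\dim\g_w\le d^{w+2}$, so the series $\prod_w(1+t^w)^{\dim\g_w}$ which
counts all chains converges for $|t|<1/d$. It remains to show that the radius of
convergence of $\chi(t)$ is at most $1/d$.

Put $x=\tr(g|V)\in[-d,d]$. The character of the degree $m$ part $\mathrm{Lie}_m$
of the free Lie algebra on $V$ is
\[
\frac1m\sum_{e|m}\operatorname{M\ddot ob}(e)\tr(g^e|V)^{m/e}=\frac{x^m}m+O(d^{m/2}).
\]
The module $\g_w$ is the kernel of the surjective bracket
$V\otimes\mathrm{Lie}_{w+1}\to\mathrm{Lie}_{w+2}$ (see \cite[\S2.4]{CV}). Thus
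\[
\tr(g|\g_w)=\frac{x^{w+2}}{(w+1)(w+2)}+O(d^{w/2}),
\]
uniformly in $g$. Now $\sum_{m\ge2}z^m/(m(m-1))=(1-z)\log(1-z)+z$, and the sum
$\sum_{m\geq2}L(t^m,g^m)/m$ converges for $|t|<d^{-1/2}$. All characters of $G$
are real. So for $0<|t|<1/d$ we have
\begin{equation}\label{eq:branch}
F(t,g)=\exp\big(a\log(1-xt)+h(t,g)\big),\qquad a=\frac{xt-1}{t^2},
\end{equation}
where $h$ is continuous on $\{0<|t|<d^{-1/2}\}\times G$, holomorphic in $t$, and
real for real $t$.

With the principal logarithm, \eqref{eq:integral} and \eqref{eq:branch} continue
$\chi$ analytically to the half disk $|t|<d^{-1/2}$, $\im t>0$. Let $t$ tend from
above to a real number $s$ slightly larger than $1/d$. The integrand stays
bounded, and its limit is real where $xs\le1$. Where $xs>1$, the logarithm tends
to $\log|1-xs|-i\pi$. By dominated convergence,
\begin{equation}\label{eq:jump}
\im\chi(t)\longrightarrow-\int_{xs>1}\sin(\pi a)\,|1-xs|^a\,e^{h(s,g)}\,dg ,
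\end{equation}
with $a$ evaluated at $t=s$. The domain of integration is an open neighborhood of
the identity. If $s$ is close enough to $1/d$ then $0<a<1$ on it, and the limit is
not zero. But if the radius of convergence exceeded $1/d$, then for $s$ near $1/d$
the function $\chi(t)$ would tend to the real number $\sum\chi_ws^w$.
\end{proof}

\section{The associative case}

\begin{theorem}\label{ass}
Both statements of Theorem~\ref{lie} hold for the associative operad.
\end{theorem}

\begin{proof}
For i), let $y$ be the commutator, that is, the difference of the two cyclic
orders on three legs. It is non-zero and alternating, and satisfies the Jacobi
identity. Nothing else about $y$ was used.

For ii), $\g_w$ is the space of cyclic words of length $w+2$. Averaging over the
cyclic group gives $\tr(g|\g_w)=x^{w+2}/(w+2)+O(d^{w/2})$. Hence
\eqref{eq:branch} holds with $a=t^{-2}$. The integrand again stays bounded as
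$t\to s$, because $\re a>0$, so \eqref{eq:jump} holds. Now $\sin(\pi a)$ does not
depend on $g$, and the limit is non-zero whenever $s^{-2}$ is not an integer. The
proof ends as before.
\end{proof}

\section{The commutative case}

Let $P=\C[z_1,\dots,z_d]$ with the standard Poisson bracket, and let
$\m=(z_1,\dots,z_d)$. For the commutative operad $\g_w=\Sym^{w+2}V$, so that
$\LO_n=\m^2$ and $\LO_n^+=\m^3$. The Lie algebra of all polynomial Hamiltonian
vector fields is $\ham_{2n}=P/\C$. It has one further summand $\g_{-1}=V$.

\subsection{The stable range}

\begin{theorem}\label{comrange}
For the commutative operad, $\psi_n^+$ is bijective in degrees $k\le2n$, onto in
degree $2n+1$, and not onto in degree $2n+2$. For even $w>0$, it is an
isomorphism in weight $w$ if and only if $w\le2n$.
\end{theorem}

\begin{proof}
A graph with two hairs at one vertex is zero in $\HG_{(1^{2n+2})}$. So this
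complex vanishes in degrees $k\le2n+1$, and the positive statements follow from
Corollary~\ref{range}.

Let $\Theta$ be the graph with two vertices joined by three edges, and let $j>n$.
The disjoint union $\Theta^j$ is a cycle of degree and weight $2j$, and all of its
automorphisms preserve its orientation. Apply the cutting map of
Theorem~\ref{main}. The terms which cut two edges of one component vanish. The
remaining $3^{n+1}\binom j{n+1}$ terms are permuted transitively by the
automorphisms of $\Theta^j$, so they are equal. An automorphism of one of these cut
graphs preserves the pairing of the hairs by components. It therefore extends to
$\Theta^j$, and its sign, including the sign of the permutation of the hairs, is
the sign of the extension, namely $+1$. So the cut graph is non-zero, and
$\Theta^j$ is not in the image of $\psi_n$. As there are no boundaries of degree
and weight $2j$, its class is not in the image of $\psi_n^+$.
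\end{proof}

\subsection{Growth of the homology}

Here $\chi(t)$ converges for $|t|<1$. The integrand in \eqref{eq:integral}
oscillates, so the difficulty is to rule out cancellation. We do so by letting
$t$ approach $1$ at an angle for which a single non-degenerate saddle dominates
the integral. Put
\[
\alpha=\frac\pi{d+1},\qquad\nu=\cos^{d+1}\alpha,\qquad\kappa=\zeta(d+1)\,\nu,\qquad
\Phi(u)=-\re\prod_{a=1}^d\frac1{1+iu_a}\quad(u\in\R^d).
\]

\begin{lemma}\label{max}
The function $\Phi$ tends to $0$ at infinity. Its maximum is $\nu$, and this is
attained only at the two points $\pm(\tan\alpha,\dots,\tan\alpha)$.
\end{lemma}

\begin{proof}
The first statement is clear. Write $u_a=\tan\beta_a$ with $|\beta_a|<\pi/2$, so
that $\Phi=-\cos(\sum\beta_a)\prod\cos\beta_a$. If $\Phi>0$, there is a $\beta_0$
with $|\beta_0|<\pi/2$ such that $\beta_0+\dots+\beta_d$ is an odd multiple of
$\pi$, and then $\Phi=\prod_{a=0}^d\cos\beta_a$. The mean $\bar\beta$ of these
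$d+1$ angles satisfies $|\bar\beta|\geq\alpha$. Since $\log\cos$ is strictly
concave, $\Phi\le\cos^{d+1}\bar\beta\le\nu$, with equality exactly when all the
angles equal $\alpha$ or all equal $-\alpha$.
\end{proof}

\begin{lemma}\label{upper}
Let $|t|=e^{-\sigma}$ and $g\in G$. Write the eigenvalues of $tg$ on $V$ as
$e^{-\sigma(1+iu_a)}$, with $u_a$ real and $|\sigma u_a|\le\pi$. Then as
$\sigma\to0^+$, uniformly in $\arg t$ and $g$,
\[
\sigma^d\log|F(t,g)|\le\kappa-(\nu-\Phi(u))+o(1).
\]
\end{lemma}

\begin{proof}
Put $\xi_a=\sigma(1+iu_a)$, numbered so that $\xi_1,\xi_2$ come from mutually
inverse eigenvalues of $g$. Then
\[
t^2L(t,g)=\prod_a\frac1{1-e^{-\xi_a}}+O(1),\qquad
\frac1{1-e^{-\xi_a}}=\frac1{\xi_a}+O(1),\qquad
t^{-2}=1+O(|\xi_1|+|\xi_2|).
\]
Since $|\sigma/\xi_a|\le1$, it follows that
$\sigma^dL(t,g)=\prod_a(\sigma/\xi_a)+O(\sigma)$. Hence
$-\sigma^d\re L(t,g)=\Phi(u)+o(1)$. For each fixed $m\ge2$, the same estimate and
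Lemma~\ref{max} give $-\sigma^d\re L(t^m,g^m)\le\nu m^{-d}+o(1)$. Finally
\begin{equation}\label{eq:tail}
\sum_{w\geq1}(\dim\g_w)\,e^{-ws}=O(s^{-d})\quad\text{for all }s>0,
\end{equation}
so $\sigma^dL(t^m,g^m)=O(m^{-d})$ uniformly in $m$. We may therefore divide the
estimates by $m$ and sum them.
\end{proof}

\begin{proposition}\label{saddle}
Let $\eta=1+i\tan\alpha$ and $t_\sigma=e^{-\sigma\eta}$. Then
$\sigma^d\log|\chi(t_\sigma)|\to\kappa$ as $\sigma\to0^+$.
\end{proposition}

\begin{proof}
Let $g_\theta$ be the diagonal matrix with entries
$e^{\pm i\theta_1},\dots,e^{\pm i\theta_n}$. By Weyl's integration formula,
\[
\chi(t)=\int_{[-\pi,\pi]^n}F(t,g_\theta)\Delta(\theta)\,d\theta,\qquad
\Delta(\theta)=C\prod_{\beta}4\sin^2(\beta(\theta)/2),
\]
where $C>0$ and $\beta$ runs over the $n^2$ positive roots. Put
$\Delta_0(\theta)=C\prod\beta(\theta)^2$. Then $\Delta\le\Delta_0$, and
$\Delta/\Delta_0\to1$ as $\theta\to0$.

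We first study the integrand near $\theta=0$. For $v\in\C^n$ with all $|v_j|<1/6$,
set
\[
f_\sigma(v)=-\sigma^d\sum_{m\geq1}\frac1mL(t_\sigma^m,g_{\sigma v}^m),
\qquad\text{so that}\qquad F(t_\sigma,g_{\sigma v})=\exp(\sigma^{-d}f_\sigma(v)).
\]
Because $w+2\le3w$, the eigenvalues of $t_\sigma^wg_{\sigma v}$ on $\g_w$ have
modulus at most $e^{-w\sigma/2}$. By \eqref{eq:tail}, the $m$th term of $f_\sigma$
is $O(m^{-d-1})$, uniformly in $\sigma$ and $v$. So the $f_\sigma$ are holomorphic
and uniformly bounded, and passing to the limit term by term gives
\[
f_\sigma(v)\longrightarrow f_0(v)=-\zeta(d+1)\prod_{j=1}^n\frac1{\eta^2+v_j^2}.
\]
By Vitali's theorem the Taylor coefficients converge as well. Each $f_\sigma$ is
invariant under permutations and sign changes of the $v_j$. Thus for small real
$v$, uniformly in $\sigma$,
\[
f_\sigma(v)=f_\sigma(0)-c_\sigma|v|^2+O(|v|^4).
\]
Using $\eta=e^{i\alpha}/\cos\alpha$ and $(d+1)\alpha=\pi$, we find
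\[
\re f_\sigma(0)\to\kappa,\qquad
c_\sigma\to c_0=-\zeta(d+1)\eta^{-d-2}=\zeta(d+1)(\cos\alpha)^{d+2}e^{-i\alpha}.
\]
In particular $\re c_0>0$. Fix $\delta\in(0,1/6)$ such that
$\re(f_\sigma(v)-f_\sigma(0))\le-\frac12(\re c_0)|v|^2$ for all real $v$ with
$|v|\le\delta$ and all small $\sigma$.

On the region $|\theta|\le\delta\sigma$ substitute $\theta=\sigma^{n+1}x$, that is,
$v=\sigma^{d/2}x$. By dominated convergence this region contributes
\begin{equation}\label{eq:major}
F(t_\sigma,1)\,\sigma^{(n+1)(2n^2+n)}
\Big(\int_{\R^n}\Delta_0(x)e^{-c_0|x|^2}dx+o(1)\Big).
\end{equation}
By homogeneity and analytic continuation in $c_0$, the integral equals
\[
c_0^{-(2n^2+n)/2}\int_{\R^n}\Delta_0(x)e^{-|x|^2}dx\neq0 .
\]
So \eqref{eq:major} has modulus $\exp((\kappa+o(1))\sigma^{-d})$.

On the region $|\theta|>\delta\sigma$ we use Lemma~\ref{upper}. The numbers
$\sigma u_a$ are congruent to $\sigma\tan\alpha\pm\theta_j$ modulo $2\pi$. For small
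$\sigma$, the condition $|\theta|>\delta\sigma$ keeps $u$ a fixed distance away from
$(\tan\alpha,\dots,\tan\alpha)$. The congruence
$\sigma(u_1+u_2)\equiv2\sigma\tan\alpha$ keeps it a fixed distance away from the
opposite point. By Lemma~\ref{max}, $\Phi(u)\le\nu-\epsilon$ for some fixed
$\epsilon>0$. So this region contributes at most
$\exp((\kappa-\epsilon+o(1))\sigma^{-d})$, which is negligible.
\end{proof}

\begin{theorem}\label{comgrowth}
For the commutative operad and every $n\geq1$, the asymptotic formula
\eqref{eq:growth} holds. It also holds for the Euler characteristics of the
relative homology $H_*(\ham_{2n},\sy)_w$.
\end{theorem}

\begin{proof}
Let $\Psi(\sigma)=\sum_w|\chi_w|e^{-w\sigma}$. Proposition~\ref{saddle} gives
$\liminf\sigma^d\log\Psi(\sigma)\geq\kappa$. By Lemmas~\ref{max} and \ref{upper},
$|\chi(t)|\le\exp((\kappa+o(1))\sigma^{-d})$ on the whole circle $|t|=e^{-\sigma}$.
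Cauchy's inequality on the circle of radius $e^{-(1-\epsilon)\sigma}$ then gives
\[
\Psi(\sigma)\le\exp\big((\kappa+o(1))(1-\epsilon)^{-d}\sigma^{-d}\big)\sum_we^{-\epsilon w\sigma}
\]
for each $\epsilon\in(0,1)$. Hence $\log\Psi(\sigma)\sim\kappa\sigma^{-d}$. The
Tauberian theorem of Hardy and Ramanujan \cite{HR} says that if $a_w\geq0$ and
$\log\sum a_we^{-w\sigma}\sim\kappa\sigma^{-d}$ as $\sigma\to0^+$, then
\[
\log\sum_{w\le W}a_w\sim(d+1)\,\kappa^{1/(d+1)}(W/d)^{d/(d+1)}.
\]
This is \eqref{eq:growth}.

The relative chains of $(\ham_{2n},\sy)$ are the invariants in
$\wedge\g_{-1}\otimes\wedge\m^3$. So the generating function is now a Laurent series
starting in weight $-d$, and the integrand acquires the factor $\det(1-t^{-1}g|V)$.
This factor is bounded, so the upper estimates are unaffected. At
$(t_\sigma,g_{\sigma v})$ it equals $\sigma^d(\prod_j(\eta^2+v_j^2)+o(1))$,
uniformly for $|v|\le\delta$. It therefore multiplies \eqref{eq:major} by
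$(\sigma\eta)^d$, and the rest of the proof is the same.
\end{proof}

\subsection{Finiteness in each degree}

We now show that no single degree carries infinitely many classes. Etingof and
Schedler \cite{ES} proved finiteness theorems for coinvariants of Hamiltonian
vector fields by expressing them through a holonomic $D$-module, and we follow
their idea. In higher degrees the $D$-modules which arise are not obviously
finitely generated. To prove that they are, we induct on the degree for a whole
class of Lie algebras at once.

\begin{definition}
A subspace $J\subset\m^3$ is \emph{admissible} if it is a homogeneous ideal of
finite codimension in the commutative ring $P$, and $\{J,J\}\subset J$.
\end{definition}

The ideals $\m^s$ with $s\geq3$ are admissible. The square of any ideal is closed
under the Poisson bracket, so $J_s=(z_1^s,\dots,z_d^s)^2$ is admissible for
$s\geq2$.

All filtrations below are increasing, bounded below and exhaustive. For such
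filtrations $\gr H_q(C)$ is a subquotient of $H_q(\gr C)$, and a module is
finitely generated if its associated graded module is.

\subsubsection{A family of subalgebras}

Fix an admissible $J$ and an integer $r\geq1$. Let $Y=(\C^d)^r$, with points
$x=(x_1,\dots,x_r)$, coordinates $x_{ja}$, and coordinate ring $R=P^{\otimes r}$.
Choose $s\geq2$ so that $z_a^s\in J$ for all $a$. In $R[z]=P\otimes R$ put
\[
\varphi_a=z_a^s\prod_{j=1}^r(z_a-x_{ja}),\qquad
\cK=(\varphi_1,\dots,\varphi_d)^2\ \subset\ \cA=J\otimes R,\qquad Q=\cA/\cK .
\]
Then $\cK$ is a Lie algebra over $R$ under the Poisson bracket in $z$.

Each $\varphi_a$ is monic in $z_a$. So the products $z^\beta\varphi^\gamma$ with
$0\le\beta_a<s+r$ form an $R$-basis of $R[z]$, and those with $|\gamma|\geq2$ form a
basis of $\cK$. The terms of highest $z$-degree of the latter are precisely the
monomials in $J_{s+r}$. Also $Q$ is a finitely generated projective $R$-module,
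since it is the kernel of the surjection $R[z]/\cK\to(P/J)\otimes R$ between free
modules of finite rank.

\begin{lemma}\label{family}
Let $N$ be a finitely generated $R$-module with an $R$-bilinear action of $\cK$. If
$H_q(J_{s+r})$ is finite-dimensional, then the $q$th homology of the
Chevalley--Eilenberg complex $\wedge_R\cK\otimes_RN$ is finitely generated over $R$.
\end{lemma}

\begin{proof}
Give a basis element of $\cK$ of $z$-degree $e$ the weight $e-2>0$, give $N$ weight
$0$, and filter by total weight. The terms of the boundary in which $\cK$ acts on
$N$ lower the weight. The associated graded complex is therefore
$\wedge J_{s+r}\otimes_\C N$ with trivial action on $N$. Its $q$th homology
$H_q(J_{s+r})\otimes_\C N$ is finitely generated over the noetherian ring $R$.
\end{proof}

\subsubsection{Holonomic modules}

Let $D$ be the ring of polynomial differential operators on $Y$, filtered by order,
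and let $S=\gr D=\C[T^*Y]$. Recall that a $D$-module is holonomic if it has a
compatible filtration whose associated graded module is finitely generated over
$S$, with support of dimension at most $\dim Y$. We use Bernstein's theorem that
$\Tor_p^D(M,R)$ is finite-dimensional for every $p$ and every holonomic right
$D$-module $M$. (This is preservation of holonomicity under direct image to a
point, \cite[Theorem 3.2.3]{HTT}.)

For $f\in J$ let $X_f=\{f,\cdot\}$, and let $\rho(f)$ be the vector field
$(X_f(x_1),\dots,X_f(x_r))$ on $Y$. It has divergence zero. The subspace
$U=J^{\otimes r}$ is an ideal of $R$ preserved by each $\rho(f)$, and this action is
the tensor power of the adjoint action. Since $D$ is free over $R$, the right ideal
$UD$ is isomorphic to $U\otimes_RD$. It is preserved by left multiplication by
$\rho(f)$. So the Chevalley--Eilenberg complex $C=\wedge J\otimes UD$ is a complex
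of right $D$-modules.

\begin{proposition}\label{holonomic}
If $H_q(J_{s+r})$ is finite-dimensional for all $q\le k$, then $H_q(C)$ is holonomic
for all $q\le k$.
\end{proposition}

\begin{proof}
We first rewrite $C$ as $\wedge_R\cA\otimes_RUD$, in the manner of Rinehart
\cite{R}. For $a=\sum f_l\otimes h_l\in\cA$ define a vector field and a first order
operator on $Y$ by
\[
\rho(a)=\sum h_l\,\rho(f_l),\qquad
\tilde\rho(a)=\sum\rho(f_l)\circ h_l=\rho(a)+\operatorname{div}\rho(a).
\]
Letting vector fields act on the factor $R$ of $\cA$, put
$[a,b]=\{a,b\}+\rho(a)b-\rho(b)a$. This is the usual Lie bracket of an action Lie
algebroid. The boundary of $C$ is
\begin{equation}\label{eq:boundary}
\begin{split}
\partial(a_1\wedge\dots\wedge a_q\otimes u)={}&
\sum_{j<l}(-1)^{j+l+1}[a_j,a_l]\wedge a_1\wedge\cdots\widehat{a_j}\cdots\widehat{a_l}\cdots\wedge a_q\otimes u\\
&+\sum_j(-1)^{j+1}a_1\wedge\cdots\widehat{a_j}\cdots\wedge a_q\otimes\tilde\rho(a_j)u .
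\end{split}
\end{equation}
Indeed, this is the definition when all $a_j\in J$. The right side is alternating
and $\C$-multilinear, and it does not change when $h\in R$ is moved from $a_1$ to
$u$, because
\[
[ha,b]=h[a,b]-\rho(b)(h)\,a,\qquad
\tilde\rho(ha)=\tilde\rho(a)\circ h,\qquad
\tilde\rho(b)\circ h=h\,\tilde\rho(b)+\rho(b)(h).
\]

The $j$th component of $\rho(a)$ at $x$ is the value at $z=x_j$ of the Hamiltonian
vector field of $a(\cdot,x)$. An element $b\in\cK$ vanishes to second order at each
$z=x_j$. Hence $\rho(b)=0$ and $\tilde\rho(b)=0$. It follows that $[\ ,\ ]$ restricts
to the Poisson bracket on $\cK$, and induces an $R$-bilinear action of $\cK$ on $Q$.

Now let $\mathcal F_mC$ be spanned by the elements
\[
b_1\wedge\dots\wedge b_l\wedge a_1\wedge\dots\wedge a_p\otimes u\delta
\qquad(b_j\in\cK,\ a_j\in\cA,\ u\in U,\ \delta\in D)
\]
with $p+\operatorname{ord}\delta\le m$. This filtration is compatible with the
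order filtration of $D$. By \eqref{eq:boundary} it is preserved by $\partial$, and
the terms involving $[a_j,a_{j'}]$ lower it. Since $\cA\cong\cK\oplus Q$ as
$R$-modules,
\[
\gr C=\bigoplus_{l,p}\wedge^l_R\cK\otimes_R\wedge^p_RQ\otimes_RU\otimes_RS .
\]
This is a first quadrant double complex of $S$-modules. One differential,
$\partial'$, is the Chevalley--Eilenberg differential of $\cK$, acting on $Q$ as
above and trivially on $U$ and $S$. The other, $\partial''$, is the Koszul
differential of the map $Q\otimes_RS\to S$ which sends $a$ to the symbol of
$\rho(a)$.

Apply Lemma~\ref{family} with $N=\wedge^p_RQ\otimes_RU$. Since $S$ is free over $R$,
the $\partial'$-homology in position $(l,p)$ is finitely generated over $S$ for
$l\le k$. Hence $H_q(\gr C)$ is finitely generated over $S$ for $q\le k$.

Let $Z\subset T^*Y$ be the common zero set of the symbols of the $\rho(f)$, $f\in J$.
After localizing at a point outside $Z$, some element of $Q\otimes_RS$ maps to $1$,
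and wedging with it is a contracting homotopy for $\partial''$. So $H_q(\gr C)$ is
supported in $Z$. Stratify $Y$ according to which $x_j$ coincide and which are zero.
A stratum on which the $x_j$ take $e$ distinct non-zero values has dimension $de$.
As $J$ contains a power of $\m$, the values of $X_f$ at these $e$ points can be
prescribed arbitrarily. So the fibers of $Z$ over the stratum have dimension
$dr-de$. Thus $\dim Z=dr=\dim Y$.

For $q\le k$ the subquotient $\gr H_q(C)$ of $H_q(\gr C)$ is therefore finitely
generated and supported in $Z$, and $H_q(C)$ is holonomic.
\end{proof}

\begin{corollary}\label{coeff}
Under the same hypothesis, $H_q(J;J^{\otimes r})$ is finite-dimensional for all
$q\le k$.
\end{corollary}

\begin{proof}
We have $\Tor_p^D(U\otimes_RD,R)=\Tor^R_p(U,R)$, which is $U$ for $p=0$ and zero
otherwise. So $C\otimes_DR=\wedge J\otimes U$, and there is a first quadrant spectral
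sequence $\Tor_p^D(H_q(C),R)\Rightarrow H_{p+q}(J;U)$. Its terms with $q\le k$ are
finite-dimensional by Bernstein's theorem.
\end{proof}

\subsubsection{The induction}

\begin{theorem}\label{finite}
Let $n\geq1$, and let $\mathfrak h$ be a graded subalgebra of finite codimension in
$\ham_{2n}$. Then $H_k(\mathfrak h)$ is finite-dimensional for every $k$. This
applies in particular to $\LO_n^+$, to $\LO_n$ and to $\ham_{2n}$.
\end{theorem}

\begin{proof}
We show by induction on $k$ that $H_q(J)$ is finite-dimensional for all $q\le k$ and
all admissible $J$. This is clear for $k=0$. Assume it for $k$, and let $J$ be
admissible. The hypothesis of Corollary~\ref{coeff} then holds for every $r$. Since
$\Sym^rJ$ is a direct summand of $J^{\otimes r}$, the space $H_q(J;\Sym^rJ)$ is
finite-dimensional for all $q\le k$ and $r\geq1$.

We gain a degree from the Weil complex $W$. This is the Chevalley--Eilenberg complex
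of the differential graded Lie algebra $J\oplus\epsilon J$, where $\epsilon$ has
degree $1$, $\epsilon^2=0$, and the differential sends $\epsilon f$ to $f$. Thus
$W=\bigoplus\wedge^qJ\otimes\Sym^rJ$, with the displayed summand in degree $q+2r$.
Filtering by $q+r$ leaves the Koszul complex, so $W$ has no homology in positive
degrees. Hence $H_{k+1}(J)\cong H_{k+2}(W/\wedge J)$. Filtering $W/\wedge J$ by $r$
leaves the Chevalley--Eilenberg complexes with coefficients in $\Sym^rJ$, $r\geq1$.
Therefore
\[
\dim H_{k+1}(J)\le\sum_{r\geq1}\dim H_{k+2-2r}(J;\Sym^rJ)<\infty ,
\]
which completes the induction.

Finally, $\mathfrak h$ contains $J=\m^s$ for some $s\geq3$. The Hochschild--Serre
spectral sequence of this subalgebra \cite{HS} converges to $H_*(\mathfrak h)$ and has
$E^1_{p,q}=H_q(J;\wedge^p(\mathfrak h/J))$. The weight filtration used in
Lemma~\ref{family} bounds the dimension of this term by
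$\dim H_q(J)\cdot\dim\wedge^p(\mathfrak h/J)$.
\end{proof}

\subsection{Hamiltonian vector fields versus graph homology}

The Gelfand--Fuchs cohomology of formal Hamiltonian vector fields is the continuous
cohomology of the completion of $\ham_{2n}$. In degree $k$ it is
$\bigoplus_w(H_k(\ham_{2n})_w)^*$.

\begin{corollary}\label{GF}
For every $n\geq1$, the Gelfand--Fuchs cohomology of the formal Hamiltonian vector
fields on $\R^{2n}$ is finite-dimensional in each degree and non-zero in infinitely
many degrees. The same holds for $H_*(\LO_n)$, where $\Op$ is the commutative operad.
\end{corollary}

\begin{proof}
By Theorem~\ref{finite} it suffices to show that the total homology is
infinite-dimensional. For $\LO_n$ this follows from Theorem~\ref{comgrowth} and
\eqref{eq:split}. Theorem~\ref{comgrowth} also gives infinitely many $w$ with
$H_*(\ham_{2n},\sy)_w\neq0$. In such a weight the Hochschild--Serre spectral sequence
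of the subalgebra $\sy$ has $E^2_{p,q}=H_p(\ham_{2n},\sy)_w\otimes H_q(\sy)$. The
non-zero term $E^2_{p,0}$ with least $p$ survives, so $H_*(\ham_{2n})_w\ne0$.
\end{proof}

\begin{corollary}\label{rank}
For the commutative operad and every $n\geq1$, the map $\psi_n^+$ has finite rank. Its
kernel and cokernel are infinite-dimensional.
\end{corollary}

\begin{proof}
We use the known degree bound for the commutative graph complex \cite{CILW}: homology
classes of connected, at least trivalent graphs of loop order $r\geq2$ have at least
$r$ vertices. Such graphs have weight $2r-2$. Taking products, we see that
$H_k(\OG^+)_w=0$ unless $w\le2k$.

Let $N=\dim\g_1+\dim\g_2$. In a non-zero wedge of $k$ homogeneous elements of $\m^3$,
at most $N$ factors have weight less than $3$, so $w\geq3(k-N)$. The two inequalities
force $w\le6N$. Thus $\psi_n^+$ vanishes in all higher weights, and has finite rank.
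Its source is infinite-dimensional by Theorem~\ref{comgrowth}, and its target contains
the non-zero classes $\Theta^j$ for all $j$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{finite} gives no explicit bound on $\dim H_k$. It depends
on the action of $\LO_n$ on a finite-dimensional variety, and we make no claim about
finiteness in each degree for the Lie and associative operads.
\end{remark}

\begin{thebibliography}{CKV2}

\bibitem[Bo]{Bo} M. Borinsky, \emph{On the Euler characteristic of the commutative
graph complex and the top weight cohomology of $\mathcal M_g$}, arXiv:2405.04190.

\bibitem[BV]{BV} M. Borinsky and K. Vogtmann, \emph{The Euler characteristic of the
moduli space of graphs}, Adv. Math. 432 (2023).

\bibitem[CILW]{CILW} R. Campos, N. Idrissi, P. Lambrechts and T. Willwacher,
\emph{Configuration spaces of manifolds with boundary}, Ast\'erisque 449 (2024),
arXiv:1802.00716.

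\bibitem[CKV1]{CKV1} J. Conant, M. Kassabov and K. Vogtmann, \emph{Hairy graphs and
the unstable homology of $Mod(g,s)$, $Out(F_n)$ and $Aut(F_n)$}, J. Topol. 6 (2013),
119--153.

\bibitem[CKV2]{CKV2} J. Conant, M. Kassabov and K. Vogtmann, \emph{Higher hairy graph
homology}, Geom. Dedicata 176 (2015), 345--374.

\bibitem[CV]{CV} J. Conant and K. Vogtmann, \emph{On a theorem of Kontsevich},
Algebr. Geom. Topol. 3 (2003), 1167--1224.

\bibitem[ES]{ES} P. Etingof and T. Schedler, \emph{Poisson traces and $D$-modules on
Poisson varieties}, Geom. Funct. Anal. 20 (2010), 958--987.

\bibitem[FKK]{FKK} B. Feigin, A. Kanel-Belov and A. Khoroshkin, \emph{On
Noetherianity of tensor modules and homology of subalgebras of vector fields},
arXiv:2211.08510.

\bibitem[F]{F} D. B. Fuchs, \emph{Finite dimensionality of homologies of the Lie
algebra of Hamiltonian vector fields on the plane}, Funct. Anal. Appl. 19 (1985),
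305--310.

\bibitem[GKF]{GKF} I. M. Gelfand, D. I. Kalinin and D. B. Fuchs, \emph{Cohomology of
the Lie algebra of Hamiltonian formal vector fields}, Funct. Anal. Appl. 6 (1972),
193--196.

\bibitem[HR]{HR} G. H. Hardy and S. Ramanujan, \emph{Asymptotic formulae for the
distribution of integers of various types}, Proc. London Math. Soc. (2) 16 (1917),
112--132.

\bibitem[HZ]{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli
space of curves}, Invent. Math. 85 (1986), 457--485.

\bibitem[HS]{HS} G. Hochschild and J.-P. Serre, \emph{Cohomology of Lie algebras},
Ann. of Math. 57 (1953), 591--603.

\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse
sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem[K1]{K1} M. Kontsevich, \emph{Formal (non)commutative symplectic geometry},
The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993, 173--187.

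\bibitem[K2]{K2} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology},
First European Congress of Mathematics, Vol. II, Birkh\"auser, 1994, 97--121.

\bibitem[KM]{KM} D. Kotschick and S. Morita, \emph{The Gel'fand--Kalinin--Fuks class
and characteristic classes of transversely symplectic foliations}, arXiv:0910.3414.

\bibitem[Mo]{Mo} S. Morita, \emph{Generators for the tautological algebra of the
moduli space of curves}, Topology 42 (2003), 787--819.

\bibitem[MSS]{MSS} S. Morita, T. Sakasai and M. Suzuki, \emph{Computations in formal
symplectic geometry and characteristic classes of moduli spaces}, Quantum Topol. 6
(2015), 139--182.

\bibitem[Pe]{Pe} J. Perchik, \emph{Cohomology of Hamiltonian and related formal vector
field Lie algebras}, Topology 15 (1976), 395--404.

\bibitem[Po]{Po} G. Powell, \emph{Cyclic operads, Koszul complexes, and hairy graph
complexes}, arXiv:2512.20256.

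\bibitem[R]{R} G. S. Rinehart, \emph{Differential forms on general commutative
algebras}, Trans. Amer. Math. Soc. 108 (1963), 195--222.

\bibitem[SSW]{SSW} S. V Sam, A. Snowden and J. Weyman, \emph{Homology of Littlewood
complexes}, Selecta Math. 19 (2013), 655--698; numbering as in arXiv:1209.3509.

\end{thebibliography}

\end{document}
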